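# Partial regularity of geodesics in Donaldson's space of volume forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Geodesics in Donaldson's space of volume forms are known to be $C^{1,1}$. We prove that on closed Riemannian manifolds of dimension 2, 3 or 4, the geodesic between any two smooth endpoints is $C^\infty$ on an open dense set. Donaldson's degenerate free boundary problem has a smooth solution outside a compact null set of heights. For generic endpoints, parallel transport is a diffeomorphism between open sets of full mass. In every dimension $n\ge2$, exceptional heights occur for an open set of endpoints. This answers Donaldson's Question 2 negatively.

## 1. Introduction

Let $(X,g)$ be a closed connected Riemannian manifold of dimension $n\ge 2$, with volume $dV$ and $\Delta=\operatorname{div}\nabla$. Donaldson [D] gave
$$\mathcal H=\{\phi\in C^\infty(X):1+\Delta\phi>0\}$$
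the metric $\|\psi\|_\phi^2=\int\psi^2(1+\Delta\phi)\,dV$. He showed that its sectional curvature is nonpositive, and that parallel transport along smooth paths is given by measure-preserving diffeomorphisms. Geodesics solve the case $\varepsilon=0$ of
$$\ddot\Phi\,(1+\Delta\Phi)-|\nabla\dot\Phi|^2=\varepsilon,\qquad \Phi(\cdot,0)=\phi_0,\quad \Phi(\cdot,1)=\phi_1. \tag{1}$$
Assuming enough regularity, he showed that (1) is equivalent to two free boundary problems. He asked whether these are solvable (Question 1). For $\varepsilon=0$ he singled out smooth dependence on the height $z$ as the central question (Question 2).

### Previous results

Chen [Ch], for $n=2$, and Chen–He [CH], for all $n$, solved (1) smoothly for $\varepsilon>0$. As $\varepsilon\to0$ the solutions converge uniformly to the *weak geodesic* $\Phi$. Chen–He also proved that $\mathcal H$ is nonpositively curved in Alexandrov's sense. The best general regularity theorem is $\Phi\in C^{1,1}(X\times[0,1])$, due to Chu [Chu], following Chu–Tosatti–Weinkove [CTW] in the Kähler case.

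For an oriented surface, $\mathcal H$ is the space of Kähler potentials. There, geodesics need not be $C^2$ on $X\times[0,1]$ [LV, DL], and their volume forms can degenerate [XY, GS]. Chen–Feldman–Hu [CFH] proved higher regularity for nearby endpoints. They asked whether two generic potentials are joined by a "nearly smooth" geodesic. I know of no earlier partial regularity theorem for arbitrary endpoints, even when $n=2$.

### New results

Put $\rho_t=1+\Delta\Phi(\cdot,t)$ and $H_i=\dot\Phi(\cdot,i)$ for $i=0,1$. Define
$$W_z(x)=\min_{0\le t\le1}\big(\Phi(x,t)-tz\big).$$
Since $\Phi$ is convex in $t$,
$$K_0(z):=\{W_z=\phi_0\}=\{H_0\ge z\},\qquad K_1(z):=\{W_z=\phi_1-z\}=\{H_1\le z\}.$$
Let $\Omega_z=\{H_0<z<H_1\}$ and $\Omega=\{(x,z):x\in\Omega_z\}$.

By Lemma 1 below, $u_z=\phi_1-W_z$ minimises $\int\frac12|\nabla u|^2+\rho_1u$ among $u\ge\max(\phi_1-\phi_0,z)$. This is the family in Donaldson's Question 2, with the sign of the linear term chosen so that a minimiser exists. So that question asks whether $W$ is smooth in $\Omega$.

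**Theorem A.** *Let $2\le n\le4$ and let $\phi_0,\phi_1\in\mathcal H$ be arbitrary. There is a compact set $Z\subset\mathbb R$ of measure zero, with $\dim_H Z\le (n-2)/2$, such that the following hold.*

1. *For $z\notin Z$, the sets $\Omega_z$ form a smooth family of smoothly bounded domains, and $W$ is smooth in $(x,z)$ up to their boundaries. The function $\theta=-\partial_zW$ is a classical solution of Donaldson's free boundary problem with $\varepsilon=0$:*
$$\Delta\theta=0,\quad \partial_z\theta>0\quad\text{on }\overline{\Omega_z};\qquad \theta=i,\quad |\nabla\theta|^2/\partial_z\theta=\rho_i\quad\text{on }\partial K_i(z).$$
2. *$\Phi$ is $C^\infty$ on the open set $\mathcal R=\{\dot\Phi\notin Z\}\subset X\times[0,1]$. Moreover, $\Phi$ is $C^\infty$ on an open dense subset of $X\times[0,1]$.*
3. *Suppose the critical set of $\phi_1-\phi_0$ has measure zero, as it does for a Morse function. Then for every $t$ there is an open set $X_t$ of full $\rho_t\,dV$-measure with $X_t\times\{t\}\subset\mathcal R$ and $\rho_t>0$ on $X_t$. The flow of Donaldson's vector field $-\nabla\dot\Phi/\rho_t$ gives diffeomorphisms $X_0\to X_t$, $0\le t\le 1$, carrying $\rho_0\,dV$ to $\rho_t\,dV$.*

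Parts 2 and 3 give a precise positive answer to the question of [CFH] on Riemann surfaces. The exceptional set cannot be removed.

**Theorem B.** *Let $X$ have any dimension $n\ge2$.*

1. *There are $\phi_0,\phi_1\in\mathcal H$ such that $\Omega_0\neq\emptyset$ and $z\mapsto W_z(x)$ has a corner at $z=0$ for every $x\in\Omega_0$. Their geodesic is not $C^2$ even in $X\times(0,1)$.*
2. *There is a nonempty set of pairs in $\mathcal H\times\mathcal H$, open for the sup norm, for which $W\notin C^s_{\rm loc}(\Omega)$ for every $s>n/2$.*

The main step towards Theorem A is a Sard theorem for the obstacle problem
$$v\ge0,\qquad \Delta v=f\,1_{\{v>0\}},\qquad f>0\text{ smooth}. \tag{2}$$

**Theorem C.** *Let $(v_z)$, with $z$ in an interval, solve (2) on a smooth Riemannian manifold of dimension $2\le n\le4$, not necessarily compact. Suppose that for some $c_0>0$,*
$$v_{z'}-v_z\ge c_0(z'-z)\,v_z\qquad(z<z'). \tag{3}$$
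*Then the set of $z$ for which $v_z$ has a singular free boundary point has measure zero and Hausdorff dimension at most $(n-2)/2$.*

For the Euclidean equation $\Delta v=1_{\{v>0\}}$, generic regularity is due to Monneau [M] for $n=2$ and to Figalli–Ros-Oton–Serra [FRS] for $n\le4$. A recent preprint of Kim [K] treats the classical problem for $n=5$. Franceschini–Zatoń [FZ] study the singular set for the Euclidean Laplacian with smooth $f$. We need arbitrary metrics and densities, so we prove Theorem C in full.

The truncated frequency, the squared-polynomial ansatz and the counting by frequency come from [FS, FRS, FZ]. We handle variable coefficients by flattening the ansatz, and we compare singular points directly by Harnack's inequality. For the Legendre transform see [D, DR]. Ross and Witt Nyström [RW] used a similar duality to produce irregular solutions over a disc.

Theorem A is not proved here for $n\ge5$. The dimension restriction enters only through Theorem C.

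## 2. The obstacle problems

**Lemma 1.** *We have $W_z\in W^{2,p}(X)$ for all $p<\infty$. The function $1+\Delta W_z$ vanishes on $\Omega_z$ and equals $\rho_i$ a.e. on $K_i(z)$. Among continuous functions $u\le\min(\phi_0,\phi_1-z)$ with $1+\Delta u\ge0$, the function $W_z$ is the largest. It is the only one satisfying $1+\Delta u=0$ on $\{u<\min(\phi_0,\phi_1-z)\}$.*

*Proof.* Define $W^\varepsilon$ in the same way from the smooth solution of (1). It is $C^1$. It is smooth up to the boundary in each of the three regions where the minimising $t$ is $0$, interior, or $1$. In the middle region,
$$\partial_z^2W^\varepsilon=-1/\ddot\Phi,\qquad 1+\Delta W^\varepsilon=1+\Delta\Phi-|\nabla\dot\Phi|^2/\ddot\Phi. \tag{4}$$
So $1+\Delta W^\varepsilon+\varepsilon\partial_z^2W^\varepsilon$ equals $\rho_0$, $0$, $\rho_1$ in the three regions.

Let $\varepsilon\to0$. In distributions, $0\le1+\Delta W\le C$, and $1+\Delta W=0$ on $\Omega$. By continuity this holds for each $z$, so $W_z\in W^{2,p}$. Second derivatives of $W^{2,p}$ functions agree a.e. on their coincidence set, which gives the values on $K_i(z)$.

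For a competitor $u$, the function $u-W_z$ is subharmonic on $\Omega_z$ and nonpositive on the complement. The complement is nonempty because $\int(1+\Delta W_z)>0$. Hence $u\le W_z$. Exchanging roles gives uniqueness. ∎

In particular, $W_z$ is Lipschitz in $(\phi_0,\phi_1,z)$ for the sup norm.

Set $v^0_z=\phi_0-W_z$ and $v^1_z=\phi_1-z-W_z$. Then $v^i_z$ solves (2) with $f=\rho_i$ on $X\setminus K_{1-i}(z)$. The function $v_z^0$ is convex in $z$ and vanishes for $z\le-\Lambda$, where $\Lambda=1+\max|\dot\Phi|$. Hence it satisfies (3) on $(-\Lambda,\Lambda)$ with $c_0=1/(2\Lambda)$. The same holds for $v^1_{-z}$.

At a point of $K_0(z)\cap K_1(z)$, both $v^i_z$ have a minimum. Such a point is therefore a critical point of $\phi_1-\phi_0$, with value $z$.

We use the following classical facts about (2). See [C1, C2], together with [FGS] for variable coefficients and [KN] for higher regularity. We write $\Delta_0$ for the Euclidean Laplacian.

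* **Nondegeneracy.** If $o\in\overline{\{v>0\}}$, then $\sup_{B_r(o)}v\ge cr^2$ for small $r$, with constants independent of $v$.
* **Dichotomy.** In normal coordinates at a free boundary point, $r^{-2}v(r\,\cdot)$ converges in $C^1_{\rm loc}$ as $r\to0$. At a *regular* point the limit is $\frac12f(0)(x\cdot e)_+^2$ with $|e|=1$. Otherwise the point is *singular*, and the limit is a quadratic form $p_*\ge0$ with $\Delta_0p_*=f(0)$.
* **Flatness implies smoothness.** A regular point of $v$ has a neighbourhood in which, for every solution $\tilde v$ uniformly close enough to $v$, the set $\{\tilde v>0\}$ is the region above a smooth graph. The graph, and $\tilde v$ on the closure of that region, satisfy $C^k$ bounds independent of $\tilde v$, for every $k$.

## 3. Regular heights

Call $z$ *regular* if $K_0(z)\cap K_1(z)=\emptyset$ and all free boundary points of $v^0_z$ and $v^1_z$ are regular. Let $Z$ be the set of all other heights.

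**Proposition 2.** *In every dimension, $Z$ is compact, conclusion 1 of Theorem A holds, and $\Phi$ is smooth on $\{\dot\Phi\notin Z\}$.*

*Proof.* The set $Z$ is bounded. Let $z_0$ be regular. By the facts above, all nearby $z$ are regular, and $\partial\Omega_z$ is the normal graph over $\partial\Omega_{z_0}$ of a function $\eta_z$ bounded in every $C^k$. Nondegeneracy makes $z\mapsto\eta_z$ continuous in $C^0$, hence in every $C^k$.

Let $\theta_z$ be harmonic on $\Omega_z$ and equal to $i$ on $K_i(z)$. For $z<z'$, the quotient $(W_z-W_{z'})/(z'-z)$ takes values in $[0,1]$. It is superharmonic on $\Omega_z$ and equals $1$ on $K_1(z)$. It is subharmonic on $\Omega_{z'}$ and vanishes on $K_0(z')$. So it lies between $\theta_z$ and $\theta_{z'}$, and $-\partial_zW=\theta$.

Near $\partial K_0(z_0)$ write $\Omega_z=\{(y,s):s>\eta_z(y)\}$. Differentiate $v^0_{z'}-v^0_z=\int_z^{z'}\theta_\zeta\,d\zeta$ in $s$, and let $s\downarrow\eta_z(y)$. This gives
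$$\int_{\eta_{z'}(y)}^{\eta_z(y)}\partial_s^2v^0_{z'}\,ds=\int_z^{z'}\partial_s\theta_\zeta(y,\eta_z(y))\,d\zeta .$$
On the free boundary $\nabla^2v^0=\rho_0\,\nu\otimes\nu$, where $\nu$ is the unit normal pointing into $\Omega_z$. Hence
$$\partial_z\eta=-\frac{|\nabla\theta|}{\rho_0\langle\partial_s,\nu\rangle}. \tag{5}$$
The symmetric formula holds on $\partial K_1$.

Pull the Dirichlet problem back to $\Omega_{z_0}$. Schauder theory shows that the right side of (5) is a smooth function of $\eta$, from $C^{k+1,1/2}$ to $C^{k,1/2}$, for every $k\ge1$. So if $z\mapsto\eta_z$ is $C^l$ into every $C^k$, it is $C^{l+1}$ into every $C^k$. Thus $\eta$ is smooth. So are $\theta$ and $W$, which solve Dirichlet problems with smooth data on $\Omega_z$.

Differentiating $\theta=i$ along the moving boundary gives $\partial_z\theta=|\nabla\theta|^2/\rho_i$ there. Each component of $\Omega_z$ touches both $K_0$ and $K_1$, because both $v^i_z$ are positive and strictly subharmonic in it. By Hopf's lemma, $\partial_z\theta>0$ on the boundary. As $\partial_z\theta$ is harmonic, it is positive throughout.

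Suppose $z=\dot\Phi(x,t)$ is regular. By nondegeneracy, interior points of $K_i(z)$ remain in $K_i(z')$ for $z'$ near $z$. Since $H_0(x)\le z\le H_1(x)$, this forces $x\in\overline{\Omega_z}$. Legendre duality gives
$$\theta(x,\dot\Phi)=t,\qquad \Phi=W(x,\dot\Phi)+t\dot\Phi. \tag{6}$$
Extend $\theta$ and $W$ smoothly across the boundary. Since $\dot\Phi$ is continuous and $\partial_z\theta>0$, the implicit function theorem shows that $\dot\Phi$, and then $\Phi$, is smooth. ∎

## 4. One singular point

Sections 4 and 5 prove Theorem C. Fix a singular point of $v=v_z$. Put $K=\{v=0\}$, $L=\{p_*=0\}$ and $m=\dim L$.

We use charts centred at this point in which $g(0)=\mathrm{Id}$ and $L$ is spanned by the first $m$ coordinate vectors. In such a chart set
$$A=\sqrt{\det g}\;g^{-1},\quad \mathcal L=\operatorname{div}(A\nabla\,\cdot),\quad F=\sqrt{\det g}\,f,\quad \mu=\frac{Ax\cdot x}{|x|^2},\quad Y=\frac{Ax}{\mu}.$$
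The vector field $Y$, also used in [FGS], satisfies $Y\cdot x=|x|^2$ and $DY=\mathrm{Id}+O(|x|)$.

A *model of order $k\ge1$* is such a chart together with a quadratic form $p\ge0$ satisfying
$$Yp=(2+O(|x|))\,p,\qquad \kappa:=F-\mathcal Lp=O(|x|^k).$$
In normal coordinates $Y=x$. So any quadratic form $p\ge 0$ with $\Delta_0p=f(0)$ gives a model of order 1.

If $m=n-1$, there are models of every order. In normal coordinates $y$, take $s=y_n+s_2+\dots+s_k$, with $s_j$ a homogeneous polynomial of degree $j$. The term of degree $j-1$ in $\Delta(\frac12f(0)s^2)-f$ is $f(0)\Delta_0(y_ns_j)$ plus terms independent of $s_j,\dots,s_k$. The map $s_j\mapsto\Delta_0(y_ns_j)$ is onto, so these terms can be removed successively.

Now take $x_n=s$. Let $x'=(x_1,\dots,x_{n-1})$ equal $y'$ on $\{s=0\}$ and be constant along the gradient lines of $s$. Then $A_{nj}=0$ for $j<n$, so $p=\frac12f(0)x_n^2$ gives a model of order $k$. Note that we may add to $y_ns_j$ any homogeneous harmonic polynomial of degree $j+1$ that is odd in $y_n$, and then solve again for the higher terms.

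For any model, $w=v-p$ satisfies
$$\mathcal Lw=-F1_K+\kappa,\qquad w=-p\ \text{ and }\ \nabla w=-\nabla p\ \text{ on }K. \tag{7}$$
Put $\gamma=k+\frac32$ and
$$h(r)^2=r^{1-n}\int_{\partial B_r}\mu w^2+r^{2\gamma},\qquad w_r=\frac{w(r\,\cdot)}{h(r)}.$$
Below, $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(\partial B_1)$, and $r$ is small.

**Lemma 3.** *There is $\lambda\in[2,\gamma]$ with these properties.*

(a) *$h(Rr)/h(r)\to R^\lambda$ as $r\to0$, locally uniformly in $R>0$, and $e^{C\sqrt r}r^{-\lambda}h(r)$ is nondecreasing. In particular, $c_\epsilon r^{\lambda+\epsilon}\le h(r)\le Cr^\lambda$ for every $\epsilon>0$.*

(b) *The functions $w_r$ are bounded in $H^1_{\rm loc}\cap L^\infty_{\rm loc}$.*

(c) *If $\lambda<\gamma$, every weak limit $q$ of $w_r$ as $r\to0$ is homogeneous of degree $\lambda$, with $\|q\|=1$ and $\int_{B_1}|\nabla q|^2\le\lambda$.*

We call the limits in (c) *tangents*.

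*Proof.* Put $H=h^2$ and
$$I=r^{1-n}\!\int_{\partial B_r}\!\mu\, w\,Yw+\gamma r^{2\gamma},\qquad J=r^{1-n}\!\int_{\partial B_r}\!\mu (Yw)^2+\gamma^2r^{2\gamma},$$
$$D=r^{2-n}\!\int_{B_r}\!A\nabla w\cdot\nabla w+\gamma r^{2\gamma},\qquad P=r^{2-n}\!\int_{K\cap B_r}\!Fp\ \ge0 .$$
Apply the divergence theorem to the three fields $w^2Ax/|x|$, $\ wA\nabla w$, and $(A\nabla w\cdot\nabla w)Y-2(Yw)A\nabla w$. Using (7), we get
$$rH'=2I+O(r)H,\qquad I=D+P+O(\sqrt r)(D+H),$$
$$rD'=2J-(4+O(r))P+O(\sqrt r)(D+H).$$
Here the terms containing $\kappa$ were estimated by the Poincaré inequality with boundary term:
$$r^{2-n}\int_{B_r}|\kappa|(|w|+|Yw|)\le Cr^{k+2}(D+H)^{1/2}\le C\sqrt r\,(D+H).$$

Let $N=D/H$, $\ \beta=I/H-N$ and $T=(J-2NI+N^2H)/H$. Since $I^2\le HJ$, we have $T\ge\beta^2$. Since $P\ge0$, we have $\beta\ge-C\sqrt r(1+N)$. The identities become
$$r(\log h)'=N+\beta+O(r),\qquad rN'=2T+2(N-2)\beta+O\big(r|\beta|+\sqrt r(1+N)\big). \tag{8}$$

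We first show that $N\ge2-C_1\sqrt r$. Let $G=(N-2+C_1\sqrt r)H/r^4$. The functions $r^{-2}w(r\,\cdot)$ converge in $C^1$ to the harmonic quadratic form $p_*-p$, so $G(0+)=0$. Where $G<0$ we have $0\le N<2$. There, with $u=N+\beta-2$, (8) gives
$$\frac{r^5G'}{H}\ge2u^2-(2C_1\sqrt r+Cr)|u|+\Big(\frac{C_1}2-C-CC_1r\Big)\sqrt r .$$
This is nonnegative if $C_1$ is large and then $r$ is small. Hence $G\ge0$.

Insert the lower bounds for $N$ and $\beta$ into (8), and absorb the terms $C\sqrt r|\beta|$ using $T\ge\beta^2$. We obtain
$$rN'\ge T-C\sqrt r(1+N)^2.$$
So $2C\sqrt r-(1+N)^{-1}$ is nondecreasing, and $\lambda=N(0+)\in[2,\infty]$ exists. Since $r(\log h)'\ge N-C\sqrt r(1+N)$ and $h\ge r^\gamma$, we have $\lambda\le\gamma$.

It follows that $N\ge\lambda-C\sqrt r$ and $\int_0\beta^2\,dr/r\le\int_0T\,dr/r<\infty$. With (8), this proves (a) and the $H^1$ bound.

Since $w\le0$ on $K$, Kato's inequality gives $\mathcal L|w|\ge-|\kappa|$. The local maximum principle then gives the $L^\infty$ bound.

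Finally, $TH\ge r^{1-n}\int_{\partial B_r}\mu(Yw-Nw)^2$. Integrability of $T/r$ therefore gives $x\cdot\nabla q=\lambda q$. If $\lambda<\gamma$, then $r^\gamma=o(h)$. Compactness of the trace and lower semicontinuity finish (c). ∎

From now on $p=p_*$ unless stated otherwise, so $h=o(r^2)$. On $K$ we have $p=|w|$. With $\mathcal L_r=\operatorname{div}(A(r\,\cdot)\nabla\,\cdot)$, it follows that on each fixed ball
$$\mathcal L_rw_r=-\nu_r+O(\sqrt r),\qquad\nu_r\ge0,\qquad \operatorname{supp}\nu_r\subset K/r\subset\{\operatorname{dist}(\cdot,L)\le C\sqrt h/r\}. \tag{9}$$
Testing with a cutoff shows that $\nu_r$ has locally bounded mass.

Thus tangents are locally bounded, superharmonic, and harmonic off $L$. Convergence to them is locally uniform off $L$. If $m\le n-2$, then $L$ is removable and tangents are harmonic. If $m=n-1$, their traces on $L$ are nonnegative, since $w=v$ on $L$.

The next argument follows [M, FS].

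**Lemma 4.** *Use normal coordinates and $k=1$. If $\lambda=2$, every tangent $q$ is a harmonic quadratic form whose top eigenspace contains $L^\perp$. In particular, $q|_L$ has negative trace. If $m=n-1$, then $\lambda>2$.*

*Proof.* Suppose $\lambda=2$. If $m=n-1$, apply Green's formula to $q$ and $Q=|x'|^2-(n-1)x_n^2$. As they have the same degree, $\int_{B_1}Q\,\Delta_0q=0$. Since $Q>0$ on $L\setminus\{0\}$, the function $q$ is harmonic in this case too.

Let $\hat p\ne p$ be a nonnegative quadratic form with the same trace as $p$. The model with $\hat p$ has $\lambda=2$. Put $\tau=h(r)/r^2$. Lemma 3(a) for that model gives
$$\|\tau w_r+p-\hat p\|^2\ge\|p-\hat p\|^2-C\sqrt r.$$
Since $\tau\to0$ and $\tau\ge cr^{1/4}$, we obtain $\langle q,p-\hat p\rangle\ge0$.

For harmonic $q$, the pairing $\langle q,p\rangle$ is a positive multiple of $\operatorname{tr}(D^2q\,D^2p)$. So the range $L^\perp$ of $D^2p$ lies in the top eigenspace of $D^2q$. The top eigenvalue is positive, so $q|_L$ has negative trace. For $m=n-1$ this contradicts $q|_L\ge0$. ∎

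For $m\le n-2$ we keep this model. For $m=n-1$ we fix $k\ge3$ and use a model of order $k$. It also has $\lambda>2$, because the two functions $p$ differ by $O(|x|^3)$.

**Lemma 5.** *Let $m=n-1$. The model of order $k$ can be chosen so that either $\lambda=\gamma$ or all tangents are even in $x_n$. If then $\lambda=3$, the tangent is unique.*

*Proof.* The odd part of a tangent is harmonic by reflection. So it vanishes unless $\lambda$ is an integer $j$ with $3\le j\le k+1$. Assume that $\lambda=j$.

**Step 1: a differential identity.** Let $V$ be the finite-dimensional space of functions that vanish on $L$ and are homogeneous harmonic polynomials of degree $j$ on each side of $L$. For $Q\in V$ put $Q^*=|x|^{2-n-2j}Q$. Fix a smooth radial nondecreasing $\zeta$, equal to $0$ on $B_{1/2}$ and to $1$ outside $B_1$. Define $M(r)\in V$ by
$$\langle M(r),Q\rangle=-c\,r^{-j}\int_{\mathbb R^n\setminus L}w(rx)\,\Delta_0(\zeta Q^*)\,dx,\qquad c=\frac1{n-2+2j}.$$
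If $w$ is replaced by a $j$-homogeneous function $u$, radial integration shows that the right side equals $\langle u,Q\rangle$.

The right side also equals $-c\int w\,\Delta_0(\zeta(\cdot/r)Q^*)$, integrated off $L$. Differentiate in $r$ and integrate by parts on each side of $L$. With $\chi=(x\cdot\nabla\zeta)Q^*$, this gives
$$r\langle M',Q\rangle=c\,r^{-j}h\Big(-\int_Lw_r\,[\partial_n\chi]-\int\nabla w_r\cdot\nabla\chi\Big), \tag{10}$$
where $[\partial_n\chi]=\partial_n\chi(x',0+)-\partial_n\chi(x',0-)$.

The last integral is $O(\sqrt r)\|Q\|$. This follows from (9), since $|\chi|\le C\|Q\||x_n|$ and $\sqrt h/r\le C\sqrt r$.

**Step 2: evenness.** For odd $Q$ the jump vanishes. Hence $M^{\rm odd}(r)=Q_0+O(\sqrt r)$ for some odd harmonic polynomial $Q_0$. If $Q_0=0$, all tangents are even, because $r^{j+1/2}=o(h)$.

Otherwise, change the model so that the function $p$ becomes $p+Q_0+O(|x|^{j+1})$. The new remainder is $O(|x|^j)$, so the new $\lambda$ is at least $j$. The two charts agree to first order, and the family $r^{-j}w(r\,\cdot)$ is precompact in $L^2_{\rm loc}$. So the new rescaled remainder is $r^{-j}w(r\,\cdot)-Q_0+o(1)$ in $L^2_{\rm loc}$.

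Thus either $\lambda$ has increased beyond $j$, or the new $Q_0$ is zero. Finitely many repetitions prove the first assertion.

**Step 3: cubic tangents.** Now let $\lambda=3$, with even tangents. The even elements of $V$ are
$$Q_S=-|x_n|\big(x'\cdot Sx'-\tfrac13(\operatorname{tr}S)x_n^2\big),\qquad S\text{ symmetric}.$$
Green's formula on a half-ball, applied to a tangent $q$ and $Q_{\rm Id}$, gives $\int_{L\cap B_1}q|x'|^2=0$. So $q=0$ on $L$, and $q=Q_S$ for some $S$. Superharmonicity gives $S\ge0$.

Let $M$ now denote the even part. Then $\|M\|\sim r^{-3}h$. Writing $M/\|M\|=Q_{S(r)}$, we have $S(r)\ge-o(1)$ and $w_r-Q_{S(r)}\to0$ in $L^2_{\rm loc}$. This convergence is locally uniform. Near $L$, that follows from the local maximum principle for $|w_r|$, since the functions $Q_{S(r)}$ are locally $O(|x_n|)$.

We claim that, uniformly,
$$y\cdot S(r)y=o(1)\qquad\text{for }y\in L\cap \overline{B_1}\text{ with }w_r(y)>0. \tag{11}$$
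Suppose $y\cdot S(r)y\ge2\eta>0$. Choose $\sigma=\sigma(\eta)\le\eta/(n+1)$ so that $Q_{S(r)}\le-\eta|x_n|$ on $B_\sigma(y)$. Put $b=|x'-y|^2-nx_n^2$. For $r$ small in terms of $\eta$:

* on $\partial B_\sigma(y)$, we have $b\ge\sigma^2-\eta|x_n|\ge w_r$;
* on $K/r$, we have $w_r=-f(0)r^2x_n^2/(2h)\le b$;
* off $K/r$, we have $\mathcal L_rb=-2+O(r)<\mathcal L_rw_r$.

The maximum principle gives $w_r(y)\le b(y)=0$. This proves (11).

**Step 4: convergence.** Since $[\partial_nQ_S]=-2x'\cdot Sx'$, formula (10) reads
$$r\langle M',Q_S\rangle=\|M\|\Big(\int x'\cdot Sx'\,d\sigma_r+O(\sqrt r)|S|\Big).$$
Here $\sigma_r$ is a nonnegative measure, independent of $S$, carried by $L\cap\{\frac12\le|x|\le1\}\cap\{w_r>0\}$. Let $a(r)$ be its mass.

Taking $S=S(r)$ and using (11), we get $r(\log\|M\|)'=o(1)a+O(\sqrt r)$. Taking $S=\mathrm{Id}$ then gives
$$r\frac{d}{dr}\Big\langle \frac M{\|M\|},Q_{\rm Id}\Big\rangle\ge\frac a8-C\sqrt r .$$
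The pairing is bounded, so $\int_0a\,dr/r<\infty$. Since $r\|(M/\|M\|)'\|\le C(a+\sqrt r)$, the direction $M/\|M\|$ converges as $r\to 0$. ∎

**Lemma 6.** *Let $e\perp L$ be a unit vector. Take $\alpha=1$ if $m=n-1$, and any $\alpha>0$ if $m\le n-2$. There are $c,r_0>0$ such that*
$$(v_{z'}-v_z)(re)\ge c\,(z'-z)\,r^\alpha\qquad\text{for all }z'>z,\ r<r_0.$$

*Proof.* On $\{v_z>0\}$ the difference $v_{z'}-v_z$ is harmonic. By (3), it is at least $c_0(z'-z)u$, where $u>0$ is the least harmonic majorant of $v_z$ on that set. So it suffices to show that $u(re)\ge cr^\alpha$.

If $m=n-1$, then $K\subset\{|x_n|\le C|x|^{\lambda/2}\}$ near $0$, with $\lambda>2$. Hopf's lemma for domains with Hölder continuous normal applies.

If $m\le n-2$, any subsequential limit of $u(r\,\cdot)/u(re)$ is positive and harmonic on the connected set $\mathbb R^n\setminus L$. It extends superharmonically across the polar set $L$. So it is a constant plus the Newtonian potential of a nonnegative measure on $L$, and it is constant if $n=2$. Such a function is nonincreasing along $\mathbb R_+e$. Hence $u(re/2)\ge2^{-\alpha}u(re)$ for small $r$, and we iterate. ∎

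## 5. Proof of Theorem C

Consider all pairs $\xi=(o,z)$ such that $o$ is a singular point of $v_z$. Give each the model chosen above. Split them into countably many *pieces* $\mathcal E$ with the following properties.

* The dimension $m$ is constant on $\mathcal E$.
* The frequency $\lambda$ lies in a compact interval $[\lambda_1,\lambda_2]$. If $m\le n-2$, this interval is contained in $\{2\}$ or $(2,\frac52]$. If $m=n-1$, it is contained in $(2,3)$, $\{3\}$, $(3,\gamma)$ or $\{\gamma\}$.
* The exponent $\alpha$ is constant. For $m\le n-2$ we take $\alpha<\frac12$ as small as we wish, with $\alpha<\lambda_1-2$ if $\lambda_1>2$.
* The charts have a common radius and uniform $C^2$ bounds relative to one fixed chart. The nonzero eigenvalues of $p$ are uniformly bounded above and below.
* Lemma 6 and the following bounds hold with uniform constants on a uniform range of radii:
$$|\kappa|\le C|x|^k,\qquad \sup_{B_r}|w|\le Ch(r),\qquad h(2r)\le Ch(r),\qquad h(r)\le Cr^\lambda .$$

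Write $o(\mathcal E)$ and $z(\mathcal E)$ for the sets of base points and of heights.

### Comparing two points

Let $\xi,\bar\xi\in\mathcal E$ with $d(o,\bar o)\le r$, and put $E=\max(h(r),\bar h(r))$. Regard $p$ and $\bar p$ as functions on the manifold. For each $R\ge2$ and small $r$,
$$|\bar p-p|+|v_{\bar z}-v_z|\le C_RE\quad\text{on }B_{Rr}(o). \tag{12}$$
To see this, suppose $z\le\bar z$; the other case is symmetric. On $B_{2Rr}(o)$ we have $\bar p-p\ge w-\bar w\ge-C_RE$ and $r^2|\Delta(\bar p-p)|\le C_R\sqrt r\,E$. Also $(\bar p-p)(\bar o)\le0$. Harnack's inequality bounds $\bar p-p$, and (12) follows.

Combining (12) with Lemma 6 gives $|z-\bar z|\le C\,d(o,\bar o)^{\lambda_1-\alpha}$ for nearby base points. Therefore
$$\dim_Hz(\mathcal E)\le\frac{\dim_Ho(\mathcal E)}{\lambda_1-\alpha}. \tag{13}$$

**Lemma 7.** *We always have $\dim_Ho(\mathcal E)\le m$. In addition:*

(i) *if $m\le n-2$ and $\lambda=2$, then $\dim_Ho(\mathcal E)\le m-1$;*

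(ii) *if $m=n-1$ and $\lambda<\gamma$, then $\dim_Ho(\mathcal E)\le n-2$, and the bound improves to $n-3$ if $\lambda<3$;*

(iii) *if $m=n-1$ and $\lambda=3$, then $z(\mathcal E)$ has measure zero.*

*A negative bound means that the piece is empty.*

*Proof.* Call $\xi$ *$\delta$-good at scale $r$* if $r\le\delta$, $\ h(r)\le\delta r^2$, and, when $\lambda<\gamma$, the function $w_r$ is within $\delta$ of a tangent at $\xi$ in $L^2(B_{1/\delta})$. Let $\mathcal E_{\delta,l}$ consist of the pairs that are $\delta$-good at all scales $r\le1/l$. For each $\delta$, these sets increase to $\mathcal E$ as $l\to\infty$.

**Step 1: limits.** Suppose $\xi_i,\bar\xi_i\in\mathcal E$ are $\delta_i$-good at scale $r_i$, with $\delta_i\to0$ and $d(o_i,\bar o_i)\le r_i$. Work in the chart of $\xi_i$, dilated by $1/r_i$, and pass to subsequences. Then $\bar o_i$ converges to a point $y$, and the rescaled changes of chart converge to a Euclidean isometry.

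By (12), $p_i/r_i^2$ and $\bar p_i/r_i^2$ have the same limit. So the isometry preserves $L$, the zero sets of $\bar p_i$ converge to $L$, and $y\in L$.

By (12) and elliptic estimates, $(\bar p_i-p_i)/E_i$ converges locally uniformly to an entire harmonic function $\Pi$. It vanishes on $L$, because $\bar p_i-p_i$ is nonnegative on $\{p_i=0\}$ and nonpositive on $\{\bar p_i=0\}$.

In cases (i) and (ii) we also obtain, in $L^2_{\rm loc}$,
$$\Psi:=\lim\frac{v_{\bar z_i}-v_{z_i}}{E_i}=\Pi+\bar a\,\bar q(\cdot-y)-a\,q,\qquad a,\bar a\ge0,\quad\max(a,\bar a)=1 .$$
Here $q$ and $\bar q$ are limits of tangents, the latter composed with an orthogonal map preserving $L$. The function $q$ depends only on the sequence $(\xi_i,r_i)$.

By Lemma 3(c), both have norm one and are homogeneous, with degrees in $[\lambda_1,\lambda_2]$. They inherit the other properties of tangents proved in Section 4: the eigenspace property in case (i), and evenness, superharmonicity, harmonicity off $L$ and nonnegative trace in case (ii). By monotonicity of the family, $\Psi$ has one sign.

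**Step 2: case (i).** The function $\Psi$ is entire and harmonic, hence constant. By Lemma 4, the quadratic forms $q|_L$ and $\bar q|_L$ are nonzero. Restricting to $L$, we find that $aq=\bar a\bar q$ there, that $a>0$, and that $y$ lies in the kernel of $q|_L$. This kernel has dimension at most $m-1$.

**Step 3: case (ii).** Now $\Pi$ is odd. So the even part $G=\bar a\bar q(\cdot-y)-aq$ of $\Psi$ has one sign, and it is harmonic on $\{x_n>0\}$. Such a function satisfies $G(Rx)=O(R)$ as $R\to\infty$, for each $x$ in the half-space.

Both degrees exceed $2$. Comparing leading terms gives $\bar q=q$ and $\bar a=a=1$. If $\ell$ is the degree of $q$, then
$$-\partial_yq(x)=\lim_{R\to\infty} R^{1-\ell}G(Rx)=0.$$
Thus $G=0$. Then $\Psi=\Pi$ is odd and has one sign, so it vanishes. We have shown
$$y\in L_q:=\{e\in L:\partial_eq=0\},\qquad\Psi=0. \tag{14}$$

A harmonic function of $x_n$ alone is affine, so $\dim L_q\le n-2$. Suppose equality holds. In polar coordinates on the transverse half-plane,
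$$q=\varrho^\ell(c_1\cos\ell\vartheta+c_2\sin\ell\vartheta),\qquad|\vartheta|\le\pi/2.$$
On both boundary rays, $q\ge0$ and $\partial_nq\le0$. This means
$$c_1\cos\tfrac{\ell\pi}2\ge|c_2\sin\tfrac{\ell\pi}2|,\qquad -c_1\sin\tfrac{\ell\pi}2\ge|c_2\cos\tfrac{\ell\pi}2|.$$
For $2<\ell<3$ the sine and cosine are both negative, which forces $q=0$. So $\dim L_q\le n-3$ in that range.

**Step 4: dimensions.** Let $d_0$ be the asserted bound. Steps 1–3 place $y$ in a subspace of dimension at most $d_0$ that is determined by $(\xi_i,r_i)$.

Arguing by contradiction, for each $\epsilon>0$ there is therefore a $\delta$ with the following property. For $\xi\in\mathcal E_{\delta,l}$ and $r\le1/l$, the set $o(\mathcal E_{\delta,l})\cap B_r(o)$ lies within $\epsilon r$ of a $d_0$-plane.

That set is then covered by $C\epsilon^{-d_0}$ balls of radius $C\epsilon r$ centred on it. Iterating gives $\dim_Ho(\mathcal E_{\delta,l})\le d_0+o(1)$ as $\epsilon\to0$, uniformly in $l$. The dimension bounds follow.

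**Step 5: part (iii).** Apply (14) with a constant sequence $\xi_i=\xi$. Its tangent $q$ is unique by Lemma 5. So there is $\delta(\xi)>0$ such that $\operatorname{dist}(\bar o,L_q)\le r/10$ whenever $\bar\xi$ is $\delta(\xi)$-good at the scale $r=d(o,\bar o)$.

Split $\mathcal E$ into countably many sets $\mathcal F$, each contained in some $\mathcal E_{1/j,l}\cap\{\delta(\xi)\ge1/j\}$, on which the base points are very close together and the spaces $L_q$ are nearly parallel. Each $o(\mathcal F)$ is then a Lipschitz graph over a bounded subset of an $(n-2)$-plane. Since $n\le4$, it has finite two-dimensional Hausdorff outer measure $\mathscr H^2$.

Next use $\Psi=0$. Near the point $e_n$ the rescaled differences $v_{\bar z_i}-v_{z_i}$ are harmonic, so their convergence is uniform there. We also have $E_i\le Cr_i^3$. By Lemma 6, for every $\epsilon>0$ there is therefore a $\delta$ such that
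$$|z-\bar z|\le\epsilon\,d(o,\bar o)^2\qquad\text{for }\xi,\bar\xi\in\mathcal E_{\delta,l}\text{ with }d(o,\bar o)\le1/l .$$
So $z(\mathcal F\cap\mathcal E_{\delta,l})$ has outer measure at most $C\epsilon\,\mathscr H^2(o(\mathcal F))$. Let $l\to\infty$, and then $\epsilon\to0$. ∎

### Conclusion

The following table covers all pieces when $n\le4$.

| Piece | Bound for $\dim_Ho(\mathcal E)$ | $\lambda_1-\alpha$ |
|---|---|---|
| $m\le\min(1,n-2)$ | $m$ | $\ge2-\alpha$ |
| $n=4,\ m=2,\ \lambda=2$ | $1$ | $2-\alpha$ |
| $n=4,\ m=2,\ \lambda>2$ | $2$ | $>2$ |
| $m=n-1,\ 2<\lambda<3$ | $n-3$ | $>1$ |
| $m=n-1,\ \lambda=3$ | $n-2$ | $2$ |
| $m=n-1,\ 3<\lambda<\gamma$ | $n-2$ | $>2$ |
| $m=n-1,\ \lambda=\gamma$ | $n-1$ | $k+\frac12$ |

By (13), $\dim_Hz(\mathcal E)<1$ in every row except the row $\lambda=3$ when $n=4$. Lemma 7(iii) covers that case. So the set of singular heights has measure zero. Letting $k\to\infty$, and $\alpha\to0$ for $m\le n-2$, gives the dimension bound $(n-2)/2$. ∎

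## 6. Proof of Theorem A

The critical values of the smooth function $\phi_1-\phi_0$ form a set of Hausdorff dimension zero [Fe, 3.4.3]. Near any other height, $K_0(z)$ and $K_1(z)$ lie in fixed disjoint open sets. On these sets Theorem C applies to $v^0_z$, and to $v^1_z$ with the parameter reversed. Hence $Z$ has measure zero and $\dim_HZ\le(n-2)/2$. Proposition 2 gives part 1 and smoothness on $\mathcal R$.

**Density.** Let $O\subset X\times(0,1)$ be a ball that misses $\mathcal R$. Then $\dot\Phi(O)$ is a connected subset of $Z$, hence a single point $z$. So $\Phi=W_z+tz$ on $O$. The function $W_z$ is smooth outside the nowhere dense closed set $\partial K_0(z)\cup\partial K_1(z)$. Thus every ball contains an open set on which $\Phi$ is smooth. This proves part 2.

**Part 3.** We first show that $\{H_0\in Z\}$ has measure zero. Points with $H_0=H_1$ are critical points of $\phi_1-\phi_0$, so they form a null set. Any other point has a neighbourhood $O$ on which $H_0<b<H_1$ for some constant $b$. For $0\le\chi\in C^\infty_c(O)$ and $z\le b$, Lemma 1 gives
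$$\int_{\{H_0\ge z\}}\chi\rho_0\,dV=\int(\chi+W_z\Delta\chi)\,dV.$$
The right side is Lipschitz in $z$. So the push-forward of $\chi\rho_0\,dV$ by $H_0$ is absolutely continuous and gives no mass to $Z$.

On $\mathcal R$, formula (6) and the computation (4) give
$$\ddot\Phi=\frac1{\partial_z\theta},\qquad\nabla\dot\Phi=-\frac{\nabla\theta}{\partial_z\theta},\qquad\rho_t=\frac{|\nabla\theta|^2}{\partial_z\theta}.$$
So Donaldson's vector field is $\nabla\theta/|\nabla\theta|^2$. Its trajectories are the gradient lines of $\theta_z$, parametrised by $t=\theta_z$. Also, $H_0$ is a smooth submersion on $\{H_0\notin Z\}$, with level sets $\partial K_0(z)$.

Fix $z\notin Z$. Let $\mathcal T\subset\partial K_0(z)$ be the set of points whose forward orbit under $\nabla\theta_z$ never reaches $\partial K_1(z)$. This field is divergence free. Its flow therefore maps $\mathcal T\times(0,\infty)$ injectively into $\Omega_z$, carrying $|\nabla\theta_z|\,dS\,ds$ to $dV$. Since the volume is finite, $\mathcal T$ has surface measure zero.

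Let $X_0\subset\{H_0\notin Z\}$ consist of the points whose orbits do reach $\partial K_1$. It is open by transversality, and it has full measure by Fubini's theorem. Along these orbits $\nabla\theta\ne0$, so Donaldson's flow is smooth for $0\le t\le1$. Let $X_t$ be the image of $X_0$.

The identity $\dot\rho_t=\Delta\dot\Phi$ is the continuity equation for this flow. So the flow carries $\rho_0\,dV$ to $\rho_t\,dV$. Both measures have total mass $\operatorname{Vol}(X)$, so $X_t$ has full mass. ∎

## 7. Proof of Theorem B

We build a solution whose contact set contains a thin disc, which disappears as soon as $z$ increases.

### Construction

Choose three disjoint small closed geodesic balls $N_0,N_1,N_2$. For $i=0,1$, let $D_i\subset N_i$ be a slightly smaller concentric closed ball, so that $\operatorname{dist}(\cdot,D_i)^2$ has positive Laplacian on $N_i\setminus\operatorname{int}D_i$. Put $X'=X\setminus\operatorname{int}(D_0\cup D_1)$.

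In normal coordinates on $N_2$, let $\Gamma=\{x_n=0,\ |x'|\le r_0\}\subset\operatorname{int}N_2$. Choose a smooth $\psi(x')\ge0$ that vanishes exactly for $|x'|\le r_0$ and is so small that $\Delta(x_n^2+\psi)>0$ on $N_2$.

Let $a\in C^\infty(X')$ equal $\operatorname{dist}(\cdot,D_0)^2$ on $N_0\cap X'$, equal $x_n^2+\psi$ on $N_2$, and be positive elsewhere. On the connected manifold $X'\setminus\operatorname{int}(N_0\cup N_2)$, solve $\Delta\omega=1$, with $\omega=0$ on $\partial N_0\cup\partial N_2$ and $\omega$ equal to a large constant on $\partial D_1$. By Hopf's lemma, $\omega>0$ away from $\partial N_0\cup\partial N_2$.

Let $\Theta$ be smooth and convex, zero on $(-\infty,0]$, with $\Theta'>0$ on $(0,\infty)$. Then $\Theta(\omega)$, extended by zero, is smooth on $X'$ and has positive Laplacian off $N_0\cup N_2$. For large $C$, the function $v^0=a+C\Theta(\omega)\ge0$ has $\Delta v^0>0$ on $X'$. It vanishes exactly on $\partial D_0\cup\Gamma$, with zero gradient there.

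In the same way, but without a disc, construct $v^1\ge0$ with $\Delta v^1>0$ on $X'$. It vanishes exactly on $\partial D_1$, with zero gradient there.

Extend $\varphi=v^1-v^0$ smoothly to $X$, positive on $D_0$ and negative on $D_1$. Set $(v^0,v^1)=(0,\varphi)$ on $D_0$ and $(v^0,v^1)=(-\varphi,0)$ on $D_1$. Then $v^0,v^1\in C^{1,1}(X)$.

Extend $\Delta v^0|_{X'}$ to a smooth function $\rho_0$ on $X$ with $\rho_0>0$ and $\rho_1:=\rho_0+\Delta\varphi>0$. This is possible because both inequalities hold near $X'$ for any extension, and we may add large bumps inside $D_0\cup D_1$. Multiply $v^i,\varphi,\rho_i$ by a common constant so that $\rho_0$ has mean one.

Solve $1+\Delta\phi_0=\rho_0$ and put $\phi_1=\phi_0+\varphi$. Then $\phi_0,\phi_1\in\mathcal H$. The function $u=\phi_0-v^0=\phi_1-v^1$ satisfies $1+\Delta u=\rho_01_{D_0}+\rho_11_{D_1}$. By Lemma 1, $u=W_0$. Therefore
$$K_0(0)=D_0\cup\Gamma,\qquad K_1(0)=D_1,\qquad\Omega_0=\operatorname{int}X'\setminus\Gamma .$$

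### Proof of part 1

Let $\omega^+$ be harmonic on $\operatorname{int}X'$, with value $i$ on $\partial D_i$. Let $\omega^-$ be harmonic on $\Omega_0$, with the same boundary values and with value $0$ on $\Gamma$. A hypersurface disc is regular for the Dirichlet problem, so $\omega^-<\omega^+$ on $\Omega_0$.

For every $z$, the function $W_z-W_0$ is subharmonic on $\operatorname{int}X'$. For $z>0$ it is at most $0$ everywhere and at most $-z$ on $D_1$. For $z<0$ it is at most $|z|$ everywhere and at most $0$ on $D_0\cup\Gamma$. Hence
$$W_z-W_0\le-z\,\omega^+\quad(z>0),\qquad W_z-W_0\le-z\,\omega^-\quad(z<0). \tag{15}$$
For $x\in\Omega_0$, the one-sided derivatives $t^\pm=-\partial_z^\pm W_z(x)|_{z=0}$ therefore satisfy
$$t^-\le\omega^-(x)<\omega^+(x)\le t^+.$$
This is the corner. By duality, $\dot\Phi(x,t)=0$ for $t^-\le t\le t^+$.

Now add to $\phi_0$ a small nonnegative bump, supported in $\operatorname{int}X'$ and positive on $\Gamma$. By (15), $K_0(z)$ misses $\operatorname{int}X'$ for $z>0$. So by Lemma 1 the bump does not change $W_z$ for $z\ge0$.

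For the new pair, the contact sets at height $0$ are $D_0$ and $D_1$, so this height is regular. By Proposition 2, the original $W_z(x)$ is smooth for small $z\ge0$, and $t^+=\omega^+(x)\in(0,1)$. Hence $\dot\Phi(x,t)\ge c(t-t^+)$ for $t$ slightly larger than $t^+$, with $c>0$. So $\dot\Phi(x,\cdot)$ is not differentiable at $t^+$. ∎

### Proof of part 2

Put $B=N_2$. Fix $\chi\in C_c^\infty(\operatorname{int}B)$ equal to $1$ on an open ball $B'\supset\Gamma$, and let
$$\mathfrak m(z)=\int(\chi+W_z\Delta\chi)\,dV.$$
For the pair constructed above and a small $z_1>0$, the following hold.

(a) For $|z|\le z_1$, we have $K_1(z)\cap B=\emptyset$ and $K_0(z)\cap B\subset B'$. In particular, $\mathfrak m(z)=\int_{K_0(z)\cap B}\rho_0\,dV$.

(b) $K_0(z_1)\cap B=\emptyset$.

(c) $\mathfrak m(-z_1)>0$.

Property (a) follows from continuity, and (b) from (15). If (c) failed, then $W_{-z_1}-W_0\ge0$ would be harmonic in $B$ and zero on $\Gamma$. It would then vanish on $\partial B$, contradicting (3).

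Conditions (a)–(c) are open for the sup norm of $(\phi_0,\phi_1)$. Take any pair satisfying them. Let $z_*=\max_BH_0\in(-z_1,z_1)$, attained at $x_*\in B'$. Since $\mathfrak m$ is continuous, it vanishes on $[z_*,z_1]$.

For $-z_1<z<z_*$, the function $W_z-W_{z_*}$ has Laplacian $\rho_01_{K_0(z)}$ in $B$. It vanishes at $x_*$, and by (3) it is at least $c(z_*-z)$ on $\partial B$. Let $G_B$ be the positive Green function of $B$. Green's representation and Hölder's inequality give, for every $s'>n/2$,
$$c(z_*-z)\le\int_{K_0(z)\cap B}G_B(x_*,\cdot)\,\rho_0\,dV\le C\,\mathfrak m(z)^{1/s'}.$$

Suppose $W\in C^s_{\rm loc}(\Omega)$ with $s>n/2$. Then $\mathfrak m$ is $C^s$ near $z_*$, because $\operatorname{supp}\Delta\chi\subset\Omega_z$. As $\mathfrak m$ vanishes to the right of $z_*$, we get $\mathfrak m(z)=O(|z-z_*|^s)$. Choosing $s'\in(n/2,s)$ gives a contradiction. ∎
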